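# Resolution of Singularities for Functions and Integrable One-Forms in Any Dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and statements of results

Let $K$ be a local field of characteristic zero. Greenblatt [G] showed that three kinds of coordinate changes suffice to turn an analytic function on $K^n$ into a monomial on finitely many charts. We show that the same coordinate changes also resolve, together with the function, an arbitrary analytic 1-form $\omega$ with $\omega\wedge d\omega=0$. The form $\omega=df$ describes the level sets of a function. A general $\omega$ defines a singular foliation of codimension one, which need not have a first integral of any kind. To our knowledge, such foliations had been resolved in general only for $n\le 3$.

The coordinate changes are the following.

**Definition 1.1.** An *elementary map* is one of:

- an invertible affine map of $K^n$;
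- a substitution $x_j\mapsto x_jx_k$ with $j\ne k$ (a *blowup*);
- a substitution $x_j\mapsto x_j+a$, where $a$ is a convergent series in the other variables with $a(0)=0$ (a *quasitranslation*).

**Definition 1.2.** Let $(u,v)=(u_1,\dots,u_e,v_1,\dots,v_{n-e})$ be coordinates centered at $p$, and consider the divisor $u_1\cdots u_e=0$. A *monomial* is a unit times some $u^a$. A *free coordinate* is a function $y$ with $y(p)=0$ and some $\partial y/\partial v_j(p)\neq0$. A *logarithmic form* is a form
$$\eta=\sum a_i\,\frac{du_i}{u_i}+\sum b_j\,dv_j$$
with analytic coefficients. Its *value* $\eta|_p$ is obtained by evaluating these coefficients at $p$, and the $a_i(p)$ are its *residues*. Logarithmic forms of higher degree are treated in the same way.

**Definition 1.3.** A logarithmic form $\eta$ has *type I* at $p$ if $\eta|_p\ne0$. It has *type II* at $p$ if
$$\eta=y\lambda+m(dy+m\mu).\tag{1.1}$$
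Here $y$ is a free coordinate, $m$ is a monomial vanishing at $p$, and $\lambda,\mu$ are logarithmic forms. The vector of residues of $\lambda$ is required to be a nonzero multiple of the exponent vector of $m$.

Our local theorem is as follows. Parts a)–c) are the conclusions of Theorem 1.1 of [G], and part d) is new. Write $K_0=K\setminus\{0\}$.

**Theorem 1.1.** Let $f$ be an analytic function and $\omega$ an analytic 1-form near $0\in K^n$. Suppose that neither has zero germ and that $\omega\wedge d\omega=0$. Then there are bounded open neighborhoods $U,W_1,\dots,W_N$ of $0$ and maps $\alpha_i:W_i\to U$ with the following property. Every smooth $\phi$ supported in $U$ agrees almost everywhere with a sum $\sum_i\phi_i$ of functions supported in $U$, and:

**a)** Each $\alpha_i$ is a finite composition of elementary maps, and maps $W_i\cap K_0^n$ diffeomorphically onto its image.

**b)** The set $V_i=\{\phi_i\circ\alpha_i\ne0\}$ is open, lies in $K_0^n$, and has closure in $W_i$. It is mapped diffeomorphically onto $\{\phi_i\ne0\}$. On $W_i\cap K_0^n$ the function $\phi_i\circ\alpha_i$ agrees with a smooth function on $W_i$.

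**c)** On $W_i$, both $f\circ\alpha_i$ and the Jacobian determinant of $\alpha_i$ have the form $c(x)x^a$ with $c$ nonvanishing.

**d)** For some $e$, and relative to the divisor $x_1\cdots x_e=0$, the form $\alpha_i^*\omega$ is a monomial times a logarithmic form. At the origin this form has type I, or type II with $y=x_n$.

Type II does not occur when $\omega$ is closed. In general it is needed; see the examples in Section 5.

We deduce Theorem 1.1 from a global statement. A *foliation* means a sheaf of 1-forms which is locally generated by one form $\omega$, with nonzero germs and with $\omega\wedge d\omega=0$. A blowup is *admissible* if its center is smooth and has normal crossings with the current divisor.

**Theorem 1.2.** Let $X$ be a $K$-analytic manifold of any dimension $n\geq1$, with a simple normal crossings divisor $E$ and a compact subset $P$. Let $I$ be a coherent ideal with nonzero stalks, and let finitely many foliations be given. Over a neighborhood of $P$ there is a finite sequence of admissible blowups after which the following hold at every point over $P$.

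**a)** The pullback of $I$ is generated by a monomial.

**b)** The pullback of each foliation is generated by a monomial times a logarithmic form $\eta$ with $\eta|_p\ne0$ or $d\eta|_p\ne0$.

**c)** If there is only one foliation, then $\eta$ has type I or type II.

All the centers lie over the union of $E$, the zero set of $I$, and the zero sets of the given forms.

Part a) alone is Hironaka's theorem [H]. Foliations were resolved for $n=2$ by Seidenberg [S]. For $n=3$ they were resolved by Cano and Cerveau [CC] in the nondicritical case and by Cano [C] in general. Cano's proof first reaches pre-simple singularities and then passes to simple ones. Fernández-Duque [F] carried out the second step in all dimensions. Types I and II are pre-simple, so Theorem 1.2 gives the first step in all dimensions.

For $n>3$, earlier results include local uniformization of rational foliations along rational valuations of rank one [CF]. Foliations with first integrals of Darboux type have been resolved locally [B], and by weighted blowups [ABTW]. See [CS] for a recent survey.

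There are three things we do not prove. Our centers are not claimed to be invariant under the foliation. We do not treat positive characteristic. We also do not treat foliations of higher codimension, where an example of Sanz and Sancho shows that ordinary blowups are not enough [P].

The paper proceeds as follows. In Sections 2 and 3 we principalize ideals while keeping the logarithmic Jacobian matrix diagonal. This is the condition that appears in the Hsiang–Pati problem [BBGM], [J], and here it is a tool. It singles out a module $\mathcal F$ of vector fields, corresponding to the directions in which a chart is thinnest, and this module transforms by a simple rule.

Section 4 is the heart of the argument. We discard the part of $\omega$ that is no larger than $\omega(\mathcal F)$. By integrability, the remainder is invariant under $\mathcal F$ at general points of the divisor. This leads to a problem in one direction fewer, and four applications of the inductive hypothesis solve the original problem. The idea of working with truncated integrable forms comes from [CF]. Section 5 completes the proofs.

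## 2. Gauges

Throughout, $X$ has pure dimension $n$, and everything is considered near a compact set $P$. After a blowup, $P$ is replaced by its preimage. Ideals and modules are coherent. We use that the sheaf $\mathcal O$ of analytic functions is coherent, that its stalks are Noetherian factorial domains, and that a nonvanishing vector field can be straightened. These facts hold for all our fields $K$.

The divisor $E$ is an ordered list of smooth hypersurfaces $E_a$, possibly empty or disconnected. A blowup replaces them by their strict transforms and appends the exceptional divisor. Centers of codimension one are allowed. A blowup is *toric* if its center is some $E_a\cap E_b$.

We write $\Omega$ for the logarithmic 1-forms, $\Omega^j=\bigwedge^j\Omega$, and $\Theta$ for the dual of $\Omega$. The maximal ideal at a point is $\mathfrak m$. If $m$ is a monomial and $\theta\in\Theta$, then $dm\in m\Omega$ and $\theta m\in(m)$.

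For an admissible center $Z$ with ideal $I_Z$, let $N_Z$ be the image of $dI_Z$ in $\Omega/I_Z\Omega$. Suppose $\omega_1,\dots,\omega_n$ is a local basis of $\Omega$ such that the $\omega_i$ with $i\in S$ give a basis of $N_Z$. Let $\epsilon$ be a local equation of the exceptional divisor. Then the logarithmic forms on the blowup have the basis
$$\omega_i/\epsilon\quad(i\in S),\qquad \omega_i\quad(i\notin S).\tag{2.1}$$
For the coordinate basis this is a calculation in the standard charts. It shows that $\Omega'$ is generated by $\Omega$ and $\epsilon^{-1}dI_Z$, which gives the general case.

**Lemma 2.1.** Finitely many ideals, each locally generated by monomials, can be made locally principal by toric blowups.

**Proof.** The argument is standard; compare [Go]. Only finitely many exponent vectors occur among minimal generators at points of $P$. So it suffices to make a given divisor $\sum d_aE_a$ locally of one sign.

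Call $(a,b)$ bad if $d_a>0>d_b$ and $E_a\cap E_b$ meets $P$. Blow up the first bad pair for which $d_a-d_b$ is largest. That pair is separated. The new coefficient $d_a+d_b$ lies strictly between $d_b$ and $d_a$, so every new bad pair has a smaller difference. Hence the process stops. $\square$

**Definition 2.1.** A *gauge* $G=(\Lambda,s,k)$ consists of a submodule $\Lambda\subset\Omega$, an integer $0\le k\le n$, and an ideal $(s)$. Either $(s)$ is locally generated by a monomial, or $s=0$ and $k=n$. We require the following near each point.

(i) $\Lambda$ is generated by $s\Omega$ and the differentials of finitely many functions.

(ii) $\Lambda=\bigoplus\mathcal O r_i\omega_i$, where $(\omega_i)$ is a basis of $\Omega$, the $r_i$ are monomials dividing $s$, and $r_i=s$ for $i>k$.

The gauge is *ordered* if one can take $r_1|r_2|\cdots|r_n$. This is equivalent to the ideals of minors of $\Lambda\subset\Omega$ being principal, and these ideals then determine the $(r_i)$. By Lemma 2.1, toric blowups make any gauge ordered.

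Let $(\theta_i)$ be the basis dual to $(\omega_i)$. For an ordered gauge with $k\ge1$, put $r=r_k$. Define
$$\mathcal S=\{\theta\in\Theta:\Lambda(\theta)\subset(s)\},\qquad \mathcal F=\{\theta\in\Theta:\Lambda(\theta)\subset(r)\}.$$
The module $\mathcal S$ is defined for every gauge and is generated by the $(s/r_i)\theta_i$. The module $\mathcal F$ contains $\mathcal S$. It has the basis consisting of $(r/r_i)\theta_i$ for $i\le k$ and $\theta_i$ for $i>k$. By (i), both modules are closed under brackets. The triple
$$G^+=(\Lambda+r\Omega,\ r,\ k-1)$$
is an ordered gauge, and its module $\mathcal S$ is the module $\mathcal F$ of $G$.

**Definition 2.2.** An admissible center $Z$ is *adapted* to $G$ if at each of its points there is a basis as in (ii) with the following property. Some of the $\omega_i$, say those with $i\in S$, give a basis of $N_Z$, and $s/r_i\in I_Z$ for $i\in S$.

An adapted center has an $\mathcal S$-stable ideal. By (2.1), the pullback of $G$ under its blowup is again a gauge, with the same $s$ and $k$. The new module $\mathcal S$ is the pullback of the old one. Toric centers are adapted, since for them $N_Z=0$.

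**Lemma 2.2.** At a point $p$, suppose that $\Omega=A\oplus B$ and $\Lambda=\Lambda_A\oplus qB$, where $q$ is a monomial and $qA\subset\Lambda_A\subset A$. Suppose also that $\Lambda=\bigoplus\mathcal Om_l\eta_l$ for a basis $(\eta_l)$ of $\Omega$ and monomials $m_l|q$. Let $\bar\eta_l$ be the $A$-component of $\eta_l$.

Then $\bar\eta_l\equiv\eta_l$ modulo $(q/m_l)\Omega$. Moreover there is a set $L$, containing every $l$ with $(m_l)\ne(q)$, such that $(\bar\eta_l)_{l\in L}$ is a basis of $A$ and $\Lambda_A=\bigoplus_{l\in L}\mathcal Om_l\bar\eta_l$.

**Proof.** The $B$-component of $m_l\eta_l$ lies in $qB$, which gives the congruence. Hence the $\bar\eta_l$ with $(m_l)\neq(q)$ are independent at $p$. Complete them to a basis of $A$ using other $\bar\eta_l$. The module $\Lambda_A$ is the projection of $\Lambda$, so it is generated by $qA$ and the $m_l\bar\eta_l$ with $(m_l)\ne(q)$. $\square$

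**Lemma 2.3.** Let $G$ be ordered, with $k\ge1$.

**a)** If an adapted sequence ends with an ordered gauge $G'$, then $t=r'/r$ is a monomial and
$$\mathcal F'=t\mathcal F\mathcal O'+\mathcal S\mathcal O'.\tag{2.2}$$

**b)** A sequence adapted to $G^+$ is adapted to $G$. If the final transform of $G^+$ is ordered, then so is that of $G$, and $t$ is a unit.

**Proof.** Fix an ordered basis $(\omega_i)$ on $X$. In both parts the fields $\theta_i$ with $i>k$ remain logarithmic along the sequence. So at each stage $\Omega'=A\oplus B$, where $A$ is their annihilator and $B$ is spanned by the $\omega_i$ with $i>k$. Put $\Lambda_A=\bigoplus_{i\le k}\mathcal O'r_i\omega_i\subset A$. The transform of $\Lambda$ is $\Lambda_A\oplus sB$.

a) The elementary divisors of $\Lambda_A\subset A$ are $r_1',\dots,r_k'$. This is clear if $s=0$, and otherwise follows from Lemma 2.2 with $q=s$. In particular $r'A\subset\Lambda_A$. Thus $\mathcal F'$ has the basis consisting of $(r'/r_i)\theta_i$ for $i\le k$ and $\theta_i$ for $i>k$. This is (2.2). Pairing the $k$th field with $\omega_k$ shows that $t$ is regular.

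b) The transform of $\Lambda+r\Omega$ is $\Lambda_A\oplus rB$. Apply Lemma 2.2 with $q=r$ to a basis exhibiting the next center $Z$ as adapted to $G^+$. For $l\in S$ we have $r/m_l\in I_Z$. Hence $l\in L$ and $\bar\eta_l\equiv\eta_l$ modulo $I_Z$. So the $\bar\eta_l$ with $l\in L$, together with the $\omega_i$ with $i>k$, exhibit $Z$ as adapted to $G$.

At the last stage, the same lemma shows that the elementary divisors of $\Lambda_A$ are the first $k$ of those of the transform of $G^+$. The $k$th of these is $r$. $\square$

For an ideal $I$, let $\mathcal FI$ be the ideal generated by $I$ and all $\theta h$ with $\theta\in\mathcal F$ and $h\in I$. If $I$ is $\mathcal S$-stable, then so are all the $\mathcal F^jI$, because $[\mathcal S,\mathcal F]\subset\mathcal F$. The operation $\mathcal F'$ commutes with multiplication by monomials. So (2.2) gives, by induction,
$$\mathcal F'^j(I\mathcal O')=\sum_{i=0}^jt^i(\mathcal F^iI)\mathcal O'.\tag{2.3}$$
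In particular, for $\mathcal S$-stable $I$,
$$\text{if }I\mathcal O'\text{ is generated by a monomial, then }t^j\mathcal F^jI\subset I\mathcal O'\text{ for all }j.\tag{2.4}$$
These formulas use only (2.2) and the fact that the fields are logarithmic. They therefore also apply to ideals on any intermediate space to which $\mathcal F$ lifts.

The next lemma is a truncated version of Lemma 3.1 of [BBGM].

**Lemma 2.4.** Let $G$ be ordered with $k\geq1$, and suppose $(r)\ne(s)$ at $p$. Then there are coordinates $(u,v)$ and functions $g_1,\dots,g_k$ with the following properties.

- Each $g_i$ equals $u^{a_i}$, or $u^{a_i}$ times one of the $v$'s. Different $i$ use different $v$'s, and $(u^{a_i})=(r_i)$.
- The forms $u^{-a_i}dg_i$ are independent at $p$.
- $\Lambda=\sum\mathcal O\,dg_i+s\Omega$.

**Proof.** Suppose that $g_1,\dots,g_j$ have been found, with the first two properties and with $dg_i\in\Lambda$. Put
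$$\Lambda_j=\sum_{i\le j}\mathcal O\,dg_i,\qquad W=\sum_{i\le j}\mathcal Ou^{-a_i}dg_i.$$
Let $q=r_{j+1}$ if $j<k$, and $q=s$ if $j=k$. Then
$$\Lambda+q\Omega=\Lambda_j+q\Omega.$$
Indeed, the quotients of $\Omega$ by the two sides are isomorphic finite modules, and one surjects onto the other. For $j=k$ this finishes the proof, so let $j<k$.

Let $\mathfrak g$ be spanned over $K$ by two kinds of fields. The first are the $\partial/\partial v$ for the unused $v$'s. The second are the diagonal fields $\sum\lambda_ix_i\partial/\partial x_i$, in the remaining coordinates, that kill $g_1,\dots,g_j$. These fields generate the annihilator of $W$.

The values of $\Lambda$ on $\mathfrak g$ lie in $(q)$, and they generate it. Otherwise $\Lambda\subset\Lambda_j+q\mathfrak m\Omega$, and all minors of order $j+1$ would lie in $r_1\cdots r_{j+1}\mathfrak m$. Since $s\in q\mathfrak m$, there are $F$ with $dF\in\Lambda$ and $\xi\in\mathfrak g$ such that $\xi F/q$ is a unit.

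Write $F=F_0+F_1$, where $F_0$ collects the terms of the series that are killed by $\mathfrak g$. Since $\mathfrak gF\subset(q)$, we have $F_1=qh$. Also
$$dF_0\in W\cap(\Lambda_j+q\Omega)=\Lambda_j+qW=\Lambda_j.$$
Hence $dF_1\in\Lambda$. Since $\xi F_1/q$ is a unit, $dF_1/q$ is independent of $W$ at $p$.

If $h(p)=0$, then $h$ has a nonzero derivative in an unused $v$, and we replace that coordinate by $h$.

If $h(p)\ne0$, scale $F$ so that $h(p)=1$. The term $q=u^{a_{j+1}}$ is not killed by $\mathfrak g$, so some diagonal field in $\mathfrak g$ with rational $\lambda_i$ sends $q$ to $q$. In the coordinates $x_ih^{\lambda_i}$, the functions $g_1,\dots,g_j$ keep their form and $F_1$ becomes $u^{a_{j+1}}$.

In both cases take $g_{j+1}=F_1$. $\square$

We will also use the following fact. An ideal stable under $\mathfrak g$ contains, with any $F$, its invariant part $F_0$. Indeed, modulo each $\mathfrak m^N$ the projection $F\mapsto F_0$ is a polynomial in the diagonal fields of $\mathfrak g$ and the fields $v\,\partial/\partial v$ for unused $v$. Krull's intersection theorem then applies.

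## 3. Principalization respecting a gauge

A *datum* is an ordered gauge together with an $\mathcal S$-stable ideal $I$ with nonzero stalks. A *resolution* of a datum is a sequence of adapted blowups that ends with an ordered gauge and the unit ideal. Each step is of one of two kinds.

- In a *toric* step the ideal is pulled back.
- In a *dividing* step the center lies in the zero set of the current ideal. The ideal is pulled back and then divided once by the exceptional equation.

At the end, the total pullback of $I$ is generated by a monomial.

Call two data *alike* if each germ of either one, at a point of its compact set, is isomorphic to such a germ of the other. Isomorphisms must respect the labels of $E$.

**Theorem 3.1.** One can assign a resolution to every datum, in a way that is natural in the following sense. Alike data receive sequences with the same length and the same kinds of steps, and their toric steps use the same labels. Every isomorphism between their germs lifts through the sequences and matches the centers.

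The proof is by induction on $k$, for all $n$ at once. It uses derivative ideals along a module of vector fields as in [BB], and gluing by naturality as in [W] and [Ko].

Suppose $k=0$. If $s=0$, then $n=0$ and there is nothing to do. Otherwise $\mathcal S=\Theta$. Stability under the fields $x_i\partial/\partial x_i$ and $\partial/\partial v_j$ shows, by Krull's theorem as above, that $I$ is generated by monomials. Make it principal by Lemma 2.1. Then go through the current labels, and for each one take as a dividing center the part of $E_a$ along which the ideal vanishes. Each such pass lowers the largest exponent. All these steps are natural.

From now on let $k\ge1$, and assume the theorem for $k-1$. We first treat an $\mathcal S$-stable ideal $J$ with $\mathcal FJ=\mathcal O$.

A *contact function* at $p\in V(J)$ is a function $g\in rJ$ such that $dg\in\Lambda$ and $\theta g/r$ is a unit for some $\theta\in\mathcal F$. It is then also a contact function at nearby points of $V(J)$. The hypersurface $H=\{g/r=0\}$ is smooth, is transverse to $E$, and contains $V(J)$.

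**Lemma 3.2.** Contact functions exist at every $p\in V(J)$. Given two of them, $g$ and $\tilde g$, there is a local product structure $X=H\times K$, with last coordinate $z$, such that $E$ comes from $H$ and
$$g=rz,\qquad \Lambda=\Lambda_H\mathcal O\oplus\mathcal O\,d(rz),\qquad J=(z)+J_H\mathcal O.\tag{3.1}$$
Here $r$ is taken to be a function on $H$, and the subscript $H$ denotes restriction. Moreover:

- $(\Lambda_H,s,k-1)$ is an ordered gauge, and $J_H$ is stable under its module $\mathcal S_H$.
- $\tilde H$ is a graph $z=\varphi$ with $\varphi\in J_H$, and the projection $\tilde H\to H$ identifies the restricted gauges and ideals.

**Proof.** We have $(r)\ne(s)$ at $p$, since otherwise $\mathcal FJ=J$. Take coordinates as in Lemma 2.4, and let $\mathfrak g\subset\mathcal S$ be the space of fields from its proof for $j=k$.

Choose $\theta_1,\dots,\theta_k$ dual to the forms $u^{-a_i}dg_i$. We may take $\theta_i=\partial/\partial v$ if $g_i=u^{a_i}v$, and $\theta_i$ diagonal otherwise. Then $\mathcal F$ is generated by $\mathfrak g$ and the $(r/r_i)\theta_i$. Since $\mathfrak gJ\subset\mathfrak m$ and $\mathcal FJ=\mathcal O$, some $z_0\in J$ has a nonzero linear term in a variable $v$ with $g_i=rv$.

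Let $g$ be the $\mathfrak g$-invariant part of $rz_0$. It lies in $rJ$, and it contains a nonzero multiple of the term $rv$. Also $dg\in W\cap r\Omega=rW\subset\Lambda$. So $g$ is a contact function.

Now let $g$ and $\tilde g$ be given, and put $T=\{i\le k:(r_i)=(r)\}$. Among the above generators of $\mathcal F$, only the $\theta_i$ with $i\in T$ can send a contact function to a unit multiple of $r$. So for generic constants $c_i$, the field $\theta=\sum_{i\in T}c_i\theta_i$ does this for both $g$ and $\tilde g$.

The field $\theta$ kills the $g_i$ with $i\notin T$, and also $|T|-1$ independent constant combinations of the remaining $g_i$. Call these $k-1$ functions $F_l$. Then $\Lambda$ is generated by $s\Omega$, the $dF_l$, and either one of $dg$ and $d\tilde g$.

Straighten $\theta$. Both $H$ and $\tilde H$ are identified with its local space of trajectories, and $E$ and the $F_l$ descend to this space. On both hypersurfaces $\Lambda$ restricts to $\sum\mathcal O\,dF_l+s\Omega$, which is an ordered gauge. This gives (3.1). Since $\tilde g/r\in J$ is a unit times $z-\varphi$, we have $\varphi\in J_H$, and the restricted ideals agree.

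Finally, a field $\xi\in\mathcal S_H$ is the restriction of $\xi-(\xi r/r)\,z\,\partial/\partial z$, which lies in $\mathcal S$. Hence $\xi$ preserves $J_H$. $\square$

**Lemma 3.3.** Theorem 3.1 holds for data whose ideal $J$ satisfies $\mathcal FJ=\mathcal O$.

**Proof.** Since $(s/r)\mathcal F\subset\mathcal S$, we have $s/r\in J$. The points of $V(J)$ at which $J_H=0$ form a smooth hypersurface that is open and closed in $V(J)$. By (3.1) it is adapted. Use it as a dividing center. We may then assume that $J_H$ has nonzero stalks.

Cover $P\cap V(J)$ by finitely many compact sets, each having a contact function defined near it. Let $H$ be the disjoint union of the corresponding hypersurfaces, and apply the inductive hypothesis to the datum on $H$. Copy the resulting sequence on $X$ as follows. A toric step uses the same labels. A dividing center in the transform $H_j$ is regarded as a center in $X_j$.

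Let $\mu_j$ be the product of the exceptional equations of the dividing steps so far. The transform $J_j$ is the unit ideal off $H_j$. Near $H_j$, the description (3.1) persists with $z_j=z/\mu_j$ in place of $z$ and $r\mu_j$ in place of $r$.

To see that a dividing center $Z$ is adapted, take an adapted basis on $H_j$ and add the form
$$\frac{d(r\mu_jz_j)}{r\mu_j}\equiv dz_j\pmod{I_Z\Omega}.$$
The remaining requirement holds because $s/(r\mu_j)\in J_j\subset I_Z$.

We check that the centers obtained from two contact functions at the same point agree. By Lemma 3.2 and naturality, the projection $\tilde H\to H$ lifts to the transforms and matches their centers. Inductively, near $V(J_j)$ the hypersurface $\tilde H_j$ is the graph $z_j=\varphi/\mu_j$, with $\varphi/\mu_j\in J_j$, and the lifted map is again the projection. This map is the identity on $V(J_j)$, which contains the dividing centers. Hence the centers agree, and they glue to closed submanifolds near $P$.

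Different choices of covers and contact functions, and alike data on $X$, give alike data on $H$. The same argument therefore proves independence of the choices and naturality. At the end the ideal is the unit ideal, and we order the gauge by Lemma 2.1. $\square$

**Proof of Theorem 3.1.** Let $N$ be the least integer such that $\mathcal F^NI=\mathcal F^{N+1}I$ at all points of $P$. It exists by Noetherianity and compactness. We use induction on $N$.

The ideal $\mathcal F^NI$ is $\mathcal F$-stable, so we may resolve it for the gauge $G^+$. By Lemma 2.3 b), this sequence is adapted to $G$, and the new $\mathcal F$ is the pullback of the old one. Its dividing steps are also dividing steps for $I$, because $I\subset\mathcal F^NI$. The transform $I_1$ of $I$ satisfies $\mathcal F^NI_1=\mathcal O$. If $N=0$ we are done.

Otherwise apply Lemma 3.3 to $J=\mathcal F^{N-1}I_1\supset I_1$. By (2.4) we have $t\in J\mathcal O'$. So in (2.3), applied to $I_1$, the term $t^N\mathcal O'$ is contained in the preceding term $t^{N-1}J\mathcal O'$. Thus $N$ has decreased. Every step used is natural. $\square$

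## 4. Integrable pairs

Fix an ordered gauge, with $n\geq1$. An *$\mathcal S$-model* is a finite sequence of admissible blowups whose centers have $\mathcal S$-stable ideals. The fields of $\mathcal S$ remain logarithmic along such a sequence. We define *$\mathcal F$-models* in the same way. Adapted sequences and $\mathcal F$-models are both $\mathcal S$-models. We write $L_\theta$ for the Lie derivative.

**Definition 4.1.** A *pair* $(\mathcal M,\rho)$ consists of a module $\mathcal M$ with nonzero stalks and an ideal $(\rho)$, such that $\rho\Omega\subset\mathcal M\subset\Omega$. The ideal $(\rho)$ is locally generated by a monomial. When $s=0$ we also allow $\rho=0$.

On a model, $\mathcal M$ is replaced by $\mathcal M\mathcal O'+\rho\Omega'$. On any model we let $\sigma$ be the largest monomial dividing $\mathcal M$, and we put
$$\mathcal N=\sigma^{-1}\mathcal M,\qquad \tau=\rho/\sigma.$$
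The pair is *integrable* if $\mathcal M(\mathcal S)\subset(\rho)$, if $L_{\mathcal S}\mathcal M\subset\mathcal M$, and if on every $\mathcal S$-model
$$\mathcal N\wedge\mathcal N\subset\tau\Omega^2,\qquad \mathcal N\wedge d\mathcal N\subset\tau\Omega^3.\tag{4.1}$$

Integrability passes to $\mathcal S$-models, because $L_{a\theta}\omega=aL_\theta\omega+\omega(\theta)\,da$.

**Definition 4.2.** A form $\eta\in\Omega$ is *good* at $p$ if $\eta|_p\ne0$ or $d\eta|_p\ne0$. For a monomial $q$, a form $\beta\in\Omega$ is *$q$-tame* if $d\beta\equiv\gamma\wedge\beta$ modulo $q\Omega^2$ for some $\gamma\in\Omega$.

Goodness is a logarithmic version of Kupka's condition [Ku]. The forms that are not good at $p$ make up a submodule. This submodule contains $q\Omega$ whenever the monomial $q$ vanishes at $p$. If $m$ is a monomial, then $\beta$ is $q$-tame exactly when $m\beta$ is $mq$-tame.

**Theorem 4.1.** Given finitely many integrable pairs, there is an $\mathcal S$-model on which each $\mathcal N$ contains a good form at every point of $P$. The centers lie over the union of $E$ and the zero sets of the ideals $\mathcal M(\Theta)$.

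We use induction on $k$. If $k=0$, then $\mathcal S=\Theta$, so $\mathcal M=\rho\Omega$ and $\mathcal N=\Omega$. Now let $k\ge1$, and assume the theorem for $k-1$. Each construction below is performed for all the pairs at once.

### Passing to $k-1$

The ideal $\mathfrak h=\mathcal M(\mathcal F)+(\rho)$ is $\mathcal S$-stable, since
$$\xi(\omega(\theta))=(L_\xi\omega)(\theta)+\omega([\xi,\theta]).\tag{4.2}$$
Its stalks are nonzero, because if $\rho=0$ then $\mathcal F=\Theta$ off $E$. Principalize $\mathfrak h$ by Theorem 3.1. By (2.2), the corresponding ideal on the new space is $t\mathfrak h\mathcal O'+(\rho)$, and toric blowups make this principal. So we may assume that $X$ is *prepared*, meaning that the gauge is ordered and
$$\mathcal M(\mathcal F)+(\rho)=(\rho^+)\quad\text{with }\rho^+\text{ a monomial}.$$
Then $\sigma|\rho^+$ and $\rho^+|\rho$. Put $\tau^+=\rho^+/\sigma$.

Let $\mathcal M_0=\mathcal M+\rho^+\Omega$, and let $\mathcal M_{j+1}$ be generated by $\mathcal M_j$ and $L_{\mathcal F}\mathcal M_j$. This chain stabilizes near $P$, at a module which we call $\mathcal M^+$. Each $\mathcal M_j$ is stable under $L_{\mathcal S}$. By (4.2), $\mathcal M_j(\mathcal F)\subset(\rho^+)$. Write $\mathcal N_j=\sigma^{-1}\mathcal M_j$ and $\mathcal N^+=\sigma^{-1}\mathcal M^+$.

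**Lemma 4.2.** The pair $(\mathcal M^+,\rho^+)$ is integrable for the gauge $G^+$. On every $\mathcal F$-model, the largest monomial dividing $\mathcal M^+$ is $\sigma$.

**Proof.** The module $\sigma\Omega$ is stable under $L_{\mathcal F}$, so $\mathcal M\subset\mathcal M^+\subset\sigma\Omega$. This gives the second assertion.

It remains to prove (4.1) for $\mathcal N^+$ and $\tau^+$ on an $\mathcal F$-model. We can test this in the discrete valuation rings $R=\mathcal O_{(u)}$, where $u$ is a boundary coordinate dividing $\tau^+$.

Choose $\eta\in\mathcal N$ not divisible by $u$. By (4.1), $\mathcal N_R=R\eta+\tau\Omega_R$. For $\theta\in\mathcal F$, contracting $\eta\wedge d\eta$ with $\theta$ gives
$$\eta(\theta)\,d\eta-\eta\wedge\big(L_\theta\eta-d(\eta(\theta))\big)\in\tau\Omega^2.\tag{4.3}$$
Since $\eta(\theta)\in(\tau^+)$, we get $\eta\wedge L_\theta\eta\in\tau^+\Omega^2$. Hence $L_\theta\eta\in R\eta+\tau^+\Omega_R$. Thus $\mathcal N^+_R=R\eta+\tau^+\Omega_R$, and both conditions follow. $\square$

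By the inductive hypothesis there is an $\mathcal F$-model $Y\to X$ on which $\mathcal N^+$ contains a good form at every point. We call $Y\to X$ a *stage*. On $Y$ define
$$\mathcal H=\{\omega\in\Omega:\ \omega\wedge\mathcal N^+\subset\tau^+\Omega^2\}.$$
This module is coherent, contains $\mathcal N^+$, and is stable under $L_{\mathcal F}$.

### The local structure of a stage

**Lemma 4.3.** Suppose that $\tau^+$ vanishes at $p\in Y$, and let $\eta\in\mathcal N^+$ be good at $p$.

**a)** If $\eta|_p\ne0$, then $\mathcal H=\mathcal O\eta+\tau^+\Omega$ and $\eta$ is $\tau^+$-tame.

**b)** If $\eta|_p=0$, then $y=\eta(\xi)$ is a free coordinate for some $\xi\in\Theta$. Write $\tau^+=m\kappa$, where $m$ is the largest monomial divisor of $\tau^+$ with $\eta\in(y,m)\Omega$. Then there is a $\tau^+$-tame form $\zeta$ such that
$$\mathcal H=\mathcal O\eta+\mathcal O\zeta+\tau^+\Omega,\qquad \mathcal H\cap\kappa\Omega=\mathcal O\zeta+\tau^+\Omega.$$

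In both cases $\mathcal H\wedge\mathcal H\subset\tau^+\Omega^2$.

**Proof.** Part a) follows from (4.1) for $\mathcal N^+$, on completing $\eta$ to a basis.

For b), choose $\xi,\xi'\in\Theta$ such that $d\eta(\xi',\xi)$ is a unit. At $p$ this function has the same value as $\xi'(\eta(\xi))-\xi(\eta(\xi'))$. So, after exchanging the two fields if necessary, $y=\eta(\xi)$ is a free coordinate.

Write $\eta=y\eta_1+m\eta_2$, taking $\eta_1=0$ if $m$ is a unit, and put $\zeta=\kappa\eta_1$. If $m$ is not a unit, then $d\eta|_p=dy\wedge\eta_1|_p$, so $\eta_1|_p\ne0$. Modulo $m$ we have
$$0\equiv\eta\wedge d\eta\equiv y^2\eta_1\wedge d\eta_1.$$
Hence $\eta_1$ is $m$-tame, and $\zeta$ is $\tau^+$-tame.

Let $\omega\in\mathcal H$. Contracting $\omega\wedge\eta$ with $\xi$ gives
$$y\,\omega\equiv\omega(\xi)\,\eta\pmod{\tau^+}.$$
In the factorial ring $\mathcal O/(y)$, the greatest common divisor of $\tau^+$ and the coefficients of $\eta$ is $m$. Therefore $\omega(\xi)=ay+c\kappa$ for some $a$ and $c$. If $\omega\in\kappa\Omega$ we can take $a=0$.

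Now $\kappa\eta\equiv y\zeta$ modulo $\tau^+$, and $y$ is not a zero divisor modulo $\tau^+$. So $\omega\equiv a\eta+c\zeta$. This proves one inclusion in each formula. The reverse inclusions and the last assertion follow from $\eta\wedge\zeta=\tau^+\eta_2\wedge\eta_1$. $\square$

**Definition 4.3.** A point $p\in Y$ is *plain* if at $p$ we have
$$\mathcal H=\mathcal N_0+\mathcal O\zeta\quad\text{for some }\tau^+\text{-tame }\zeta.$$
It is *settled* if at $p$ we have
$$\mathcal M^+=\mathcal M_1=\mathcal M_0+\mathcal O\beta\quad\text{for some }\rho^+\text{-tame }\beta.$$

**Lemma 4.4.** At a settled point, $\mathcal N$ contains a good form.

**Proof.** We have $(\tau^+)=\mathcal N(\mathcal F)+(\tau)$ and $\tau\Omega\subset\mathcal N$. So if $\tau^+$ is a unit, then $\mathcal N$ contains a form with nonzero value.

Let $\tau^+$ vanish at $p$, and suppose that $\mathcal N$ has no good form. Then neither has $\mathcal N_0=\mathcal N+\tau^+\Omega$. Since $\mathcal N^+$ has one, the form $\beta/\sigma$ is good. It is also $\tau^+$-tame, so its value at $p$ is nonzero.

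On the other hand, for $\omega\in\mathcal N_0$ and $\theta\in\mathcal F$ the form
$$L_\theta\omega=\iota_\theta d\omega+d(\omega(\theta))$$
has value zero, because $\omega(\theta)\in(\tau^+)$. So every element of $\mathcal N_1=\mathcal N^+$ has value zero, which is a contradiction. $\square$

**Lemma 4.5.** A point $p$ is plain in each of the following cases.

(i) $\mathcal N_0$ contains a good form.

(ii) $\mathcal N^+$ contains a good form $\eta$ with $\sigma\eta\in\mathcal O\beta$, where $\beta$ is $\rho^+$-tame.

(iii) $\mathcal N_1$ contains a good form, and $(\rho^+)\ne(\rho)$ at $p$.

**Proof.** Suppose that $p$ is not plain. Then $\tau^+$ vanishes at $p$, since otherwise $\mathcal H=\Omega=\mathcal N_0$. By Lemma 4.3, every good $\eta\in\mathcal N^+$ falls under part b) of that lemma, has $\kappa(p)=0$, and lies outside $\mathcal N_0$. This excludes (i). It also shows that every element of $\mathcal H$ has value zero at $p$.

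Assume (ii). Write $\beta=q\lambda$, where $q$ is the largest monomial dividing $\beta$. No boundary coordinate divides $\lambda$, so $\eta=c\lambda$ with $c\in\mathcal O$. There are two cases.

- Suppose $c$ is not a unit. The free coordinate $y=c\lambda(\xi)$ is irreducible, so it generates $(c)$. Then $\eta\in y\Omega$ and $\kappa$ is a unit, a contradiction.
- Suppose $c$ is a unit. Then $\sigma\eta$ is a monomial multiple of $\beta$, so $\eta$ is $\tau^+$-tame. Now $\eta|_p=0$ forces $d\eta|_p=0$, again a contradiction.

Assume (iii). Then $L_\theta\omega$ is good for some $\omega\in\mathcal N$ and $\theta\in\mathcal F$. Since $\tau\in\tau^+\mathfrak m$, there is also a choice of $\omega$ and $\theta$ for which $\omega(\theta)/\tau^+$ is a unit. Each of these conditions says that a $K$-bilinear map does not vanish at $(\omega,\theta)$. So one choice satisfies both.

Put $h=\omega(\theta)$, $\delta=dh/h\in\Omega$ and $\eta=L_\theta\omega$. The contraction (4.3), applied to $\omega$, gives
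$$\omega\wedge\eta=h\Phi,\qquad \Phi=d\omega+\omega\wedge\delta+(\tau/h)\Psi,\qquad\Psi\in\Omega^2.$$
Applying $L_\theta$ gives
$$\omega\wedge L_\theta\eta=(\theta h)\Phi+hL_\theta\Phi.$$
These are truncated forms of the first two Godbillon–Vey equations [GV]. The form $\omega$ is not good, and $\tau/h$ is zero or a monomial vanishing at $p$. Hence $\Phi|_p=0$ and $(L_\theta\Phi)|_p=d\eta|_p\neq0$.

Consider the $\mathcal O$-bilinear pairing on $\mathcal H$ given by
$$\langle\omega_1,\omega_2\rangle=\big(\omega_1\wedge\omega_2/\tau^+\big)\big|_p.$$
We have just shown that $\langle\omega,\eta\rangle=0$ and $\langle\omega,L_\theta\eta\rangle\ne0$. The pairing kills $\tau^+\Omega$, because all elements of $\mathcal H$ have value zero.

Apply Lemma 4.3 to this $\eta$, and write $\omega\equiv a\eta+c\zeta$ modulo $\tau^+\Omega$. Neither $\omega$ nor $\zeta\in\kappa\Omega$ is good, so $a(p)=0$. Hence $\langle\omega,\zeta\rangle=0$. Thus $\omega$ pairs to zero with all of $\mathcal H$. This is a contradiction, because $L_\theta\eta\in\mathcal H$. $\square$

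### From one stage to the next

Given a stage $Y\to X$, consider the following ideals on $Y$:
$$(\mathcal N_1:\mathcal H),\qquad \big(\mathcal N_i+(\mathcal H\cap\kappa\Omega):\mathcal H\big)\quad(i=0,1).\tag{4.4}$$
Here $(\mathcal A:\mathcal H)=\{c:c\mathcal H\subset\mathcal A\}$. The ideal $(\kappa)$ runs over the finitely many products $\prod I_{E_a}^{c_a}$ whose exponents do not exceed the largest exponent of $\tau^+$. The ideals (4.4) contain $\tau^+$. They are $\mathcal S$-stable, because the modules involved are stable under $L_{\mathcal S}$.

Starting from $X$, use Theorem 3.1 to principalize the ideal of the first center of $Y\to X$. The result maps to the first blowup in $Y\to X$. Pull back the ideal of the second center, principalize it, and continue in this way. All these ideals are $\mathcal S$-stable. We arrive at an adapted sequence that factors through $Y$.

Next principalize the pullbacks of the ideals (4.4). Finally, use toric blowups to obtain a prepared space $X'$. On it $(\rho'^+)=(t\rho^+,\rho)$. Choose a stage $Y'\to X'$, and call it a *successor* of $Y\to X$. We have maps
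$$Y'\to X'\to Y\to X,$$
and (2.2) holds on $Y'$.

For $\omega\in\mathcal M_i$ and $\theta\in\mathcal F$,
$$L_{t\theta}\omega=tL_\theta\omega+\omega(\theta)\,dt\equiv tL_\theta\omega\pmod{t\rho^+\Omega'}.$$
Also $t\mathcal M_0\subset\mathcal M_0'$. By induction on $j$, these facts give the analogue of (2.3):
$$\mathcal M_j'=\mathcal M_0'+\sum_{i=1}^jt^i\mathcal M_i\mathcal O'.\tag{4.5}$$

**Lemma 4.6.** Let $p'\in Y'$ lie over $p\in Y$.

**a)** If $p$ is settled or plain, then $p'$ is settled.

**b)** If $p$ is not plain, then $p'$ is plain or $(\rho'^+)=(\rho)$ at $p'$.

**c)** If $p$ is not plain and $(\rho^+)=(\rho)$ at $p$, then $p'$ is plain.

**Proof.** If $p$ is settled, then (4.5) shows that $p'$ is settled, with the form $t\beta$.

For the other assertions we use the following observation. Suppose that at $p$ we have modules $\mathcal K\subset\mathcal A\subset\mathcal H$ with
$$\mathcal H=\mathcal K+\mathcal O\chi,\qquad L_{\mathcal F}\mathcal K\subset\mathcal A.$$
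Suppose also that $\mathfrak e=(\mathcal A:\mathcal H)$ is one of the ideals (4.4). Then $\mathcal A=\mathcal K+\mathfrak e\chi$. By the Leibniz rule and induction, all $j$-fold Lie derivatives of $\mathcal A$ along $\mathcal F$ lie in $\mathcal K+(\mathcal F^j\mathfrak e)\chi$. By (2.4), $t^j\mathcal F^j\mathfrak e\subset\mathfrak e\mathcal O'$. Therefore
$$\mathcal N_i\subset\mathcal A\quad\text{implies}\quad t^j\mathcal N_{i+j}\subset\mathcal A\mathcal O'\ \text{ for all }j.\tag{4.6}$$

a) Let $p$ be plain. Take $\mathcal K=\mathcal N_0$, $\mathcal A=\mathcal N_1$ and $\chi=\zeta$. Let $q$ be a monomial generating $\mathfrak e\mathcal O'$. By (4.5) and (4.6),
$$\mathcal M'^+=\mathcal M_1'=\mathcal M_0'+\mathcal O'\,tq\sigma\zeta.$$
The last form is $t\rho^+$-tame, and hence $\rho'^+$-tame.

b) Since $p$ is not plain, Lemma 4.3 b) applies at $p$. Take
$$\mathcal K=\mathcal H\cap\kappa\Omega=\mathcal O\zeta+\tau^+\Omega,\qquad\mathcal A=\mathcal N_1+\mathcal K,\qquad\chi=\eta.$$
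The module $\mathcal K$ is stable under $L_{\mathcal F}$. By (4.5) and (4.6),
$$\mathcal M'^+\subset\mathcal M_1'+\mathcal O'\beta,\qquad\beta=t\sigma\zeta,$$
and $\beta$ is $\rho'^+$-tame. Thus $\mathcal M'^+=\mathcal M_1'+(\mathcal M'^+\cap\mathcal O'\beta)$. After division by $\sigma'$, one of the two summands contains a good form. Now apply Lemma 4.5 (iii) or (ii).

c) Argue as in b), with $\mathcal A=\mathcal N_0+\mathcal K$. This time $\mathcal M_0=\mathcal M$ and $(\rho'^+)=(\rho^+)$. So
$$\mathcal M'^+\subset\mathcal M_0'+\mathcal O'\sigma\zeta,$$
and $\sigma\zeta$ is $\rho'^+$-tame. Apply Lemma 4.5 (i) or (ii). $\square$

**Proof of Theorem 4.1.** Form stages $Y_0,Y_1,Y_2,Y_3$, each a successor of the one before. Let $p_3\in Y_3$ have images $p_2,p_1,p_0$.

Suppose that neither $p_0$ nor $p_1$ is plain. Then $(\rho^+)=(\rho)$ at $p_1$ by Lemma 4.6 b), and so $p_2$ is plain by Lemma 4.6 c). Thus one of $p_0,p_1,p_2$ is always plain. By Lemma 4.6 a), the point $p_3$ is settled. Lemma 4.4 then gives a good form in $\mathcal N$.

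The space $Y_3$ is obtained from $X$ by an adapted sequence followed by an $\mathcal F$-model. So it is an $\mathcal S$-model.

The zero set of the first ideal $\mathfrak h$ lies in $E\cup V(\mathcal M(\Theta))$. The ideals (4.4) and the ideals $\mathcal M^+(\Theta)$ contain monomials. So, by induction, all later centers lie in the boundary. $\square$

## 5. Proofs of Theorems 1.1 and 1.2

**Proof of Theorem 1.2 a) and b).** Let $\Lambda$ be the module of ordinary 1-forms, with $s=0$ and $k=n$. This is a gauge, with $\mathcal S=0$. Order it, and principalize $I$ by Theorem 3.1. The pullback of $I$ remains monomial under all later admissible blowups.

Each foliation gives an integrable pair $(\mathcal O\omega,0)$. Apply Theorem 4.1 to these pairs. Here $\mathcal N=\mathcal O\eta$, and if a multiple of $\eta$ is good, then so is $\eta$. $\square$

For part c) we need a closer look at the points where $\eta|_p=0$. On the model just constructed, the ideal $\eta(\Theta)$ contains a monomial, namely $\tau^+$.

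**Lemma 5.1.** Suppose that $\eta\wedge d\eta=0$, that $\eta|_p=0$ and $d\eta|_p\ne0$, and that $\eta(\Theta)$ contains a monomial. Then $\eta(\Theta)=(y,m)$ for a free coordinate $y$ and a monomial $m$ vanishing at $p$. These can be chosen so that $\eta$ has the form (1.1), apart from the condition on residues.

Moreover, for each boundary coordinate $u$ dividing $m$ there is a function $w$ such that
$$\eta\equiv y\Big(dw-w\,\frac{dm}{m}\Big)+m\,dy\pmod{(y^2,\,yu,\,m^2)\Omega}.\tag{5.1}$$

**Proof.** Choose $\xi$, $\xi'$ and $y=\eta(\xi)$ as in the proof of Lemma 4.3. Contracting $\eta\wedge d\eta=0$ with both fields shows that $\eta(\Theta)=(y,\eta(\xi'))$. Modulo $y$ this is a principal ideal containing a monomial. So it equals $(y,m)$ for a monomial $m$ vanishing at $p$.

Write $\eta=y\eta_1+m\eta_2$. Since $d\eta|_p=dy\wedge\eta_1|_p\neq0$, there is $\xi_1\in\Theta$ with $\xi_1y=0$ and $\eta_1(\xi_1)=1$. Replace $y$ by $\eta(\xi_1)\in y+(m)$. Then $\xi_1y\in(m)$.

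Let $H=\{y=0\}$ and $\theta=\partial/\partial y$. The field $\xi_2=\xi_1-(\xi_1y)\theta$ is tangent to $H$, and $d\eta(\theta,\xi_2)$ is a unit. On $H$ we have $\eta(\theta)\in(m)$ and $\eta(\xi_2)\in(m^2)$. The restrictions of $\eta$ and $d\eta$ to $H$ are divisible by $m$. For any logarithmic field $\xi_3$ tangent to $H$,
$$\eta(\theta)\,d\eta(\xi_2,\xi_3)-\eta(\xi_2)\,d\eta(\theta,\xi_3)+\eta(\xi_3)\,d\eta(\theta,\xi_2)=0.$$
It follows that the restriction of $\eta$ to $H$ is divisible by $m^2$.

Now expand $\eta=\sum_jy^j(A_j+B_j\,dy)$, where the $A_j$ are logarithmic forms on $H$ and the $B_j$ are functions on $H$. Since $m^2$ divides $A_0$, the function $B_0$ generates $(m)$. We may therefore take $m=B_0$. This gives the form (1.1).

Put $A=\sum y^jA_j$ and $B=\sum y^jB_j$. Integrability gives
$$B\,d_HA=A\wedge(\partial_yA-d_HB).$$
The coefficient of $y$ in this equation yields
$$dA_1\equiv\frac{dm}{m}\wedge A_1\pmod m.$$
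Let $a>0$ be the exponent of $u$ in $m$, and let $D=u\,\partial/\partial u$. Contract the last congruence with $D$, and use that $u$ divides $L_DA_1$. The result is
$$A_1\equiv dw-w\,\frac{dm}{m}\pmod u,\qquad w=-A_1(D)/a.$$
Replacing $w$ by $w+B_1y$ absorbs the term $yB_1\,dy$ and gives (5.1). $\square$

**Proof of Theorem 1.2 c).** If $w(p)\ne0$ in (5.1), then $\eta$ has type II at $p$. If $w(p)=0$, then $d\eta|_p=dy\wedge dw$, so $y$ and $w$ are independent free coordinates. In this case call $p$ a *turning point*. Intrinsically, the turning points are those where $\eta|_p=0$ and $d\eta|_p$ involves none of the forms $du_i/u_i$.

Let $T_a$ be the set of turning points in $E_a$ at which the equation $u$ of $E_a$ divides $m$. By (5.1), $T_a$ is locally $\{y=w=u=0\}$. So it is an admissible center. Blow it up, and write
$$(y,w,u,m)=\epsilon\,(y',w',u',m').$$
Then $\eta'=\eta/\epsilon^2$ equals $y'\eta_1'+m'\eta_2'$, where
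$$\eta_1'=\frac{dw}{\epsilon}-w'\frac{dm}{m}+y'\gamma_1+u'\gamma_2,\qquad \eta_2'=\frac{dy}{\epsilon}+m'\gamma_3.$$
The $\gamma_i$ are pulled back from below.

By (2.1), the forms $\eta_1'$ and $\eta_2'$ are independent at each point $p'$ over $p$. Hence $\eta'(\Theta')=(y',m')$. If $\eta'|_{p'}=0$, then $d\eta'|_{p'}=dy'\wedge\eta_1'|_{p'}\neq0$. So the hypotheses of Lemma 5.1 persist. At such a point there are two cases.

- If $u'(p')=0$, we may take $\epsilon=w$. Then $\eta_1'$ has a nonzero residue along $u'$, so $p'$ is not a turning point.
- If $u'(p')\ne0$, we may take $\epsilon=u$. Then $m'$ has smaller degree than $m$.

Blow up $T_a$ for each of the current labels in turn. Every turning point lies in some $T_a$. So this lowers the largest degree of $m$ at a turning point of $P$. After finitely many such passes no turning points remain. All these centers lie in the boundary. $\square$

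**Proof of Theorem 1.1.** Apply Theorem 1.2 with $P=\{0\}$, $E=\emptyset$ and $I=(f)$. Let $\pi:X'\to X$ be the resulting proper map. Its Jacobian determinant is locally a monomial, by the chain rule.

We use the following remark. Suppose $h_1,\dots,h_c$ vanish at $0$ and have independent differentials there. Then a linear map and $c$ quasitranslations turn the hypersurfaces $h_j=0$ into the hyperplanes $x_j=0$. Indeed, first arrange that $dh_j=dx_j$ at $0$, and then straighten the hypersurfaces one at a time. A quasitranslation in $x_j$ preserves the other coordinate hyperplanes.

Let $q\in\pi^{-1}(0)$, and follow its images through the sequence of blowups. At each step, use the remark to make the center equal to $\{x_1=\dots=x_c=0\}$. After a linear change, the next image of $q$ is the origin of the chart $x_j\mapsto x_1x_j$, $2\le j\le c$. This chart is a composition of $c-1$ elementary blowups. At the last step, use the remark to straighten the components of the divisor, and also $\{y=0\}$ in the case of type II.

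We obtain a local parametrization $\beta_q$ of $X'$ at $q$ such that $\pi\circ\beta_q$ is a composition of elementary maps. On a small bounded neighborhood of $0$ it satisfies c) and d). It also satisfies a), because $\pi$ is an isomorphism off the divisor.

Finitely many of these parametrizations, $\beta_1,\dots,\beta_N$, cover the compact set $\pi^{-1}(0)$. Choose smooth functions $\psi_i$, compactly supported in their images, with $\sum\psi_i=1$ on $\pi^{-1}(U)$ for a small bounded open neighborhood $U$ of $0$. Put $\alpha_i=\pi\circ\beta_i$, and let $W_i$ be the part of its domain that lies over $U$. Define
$$\phi_i(\alpha_i(x))=\phi(\alpha_i(x))\,\psi_i(\beta_i(x))\qquad(x\in W_i\cap K_0^n),$$
and let $\phi_i=0$ elsewhere.

A point of $X'$ off the divisor is the only point in its fiber. So $\phi_i$ is well defined, and $\phi_i\circ\alpha_i$ vanishes on $W_i\setminus K_0^n$. This gives b). Finally, $\sum\phi_i=\phi$ outside the images of the coordinate hyperplanes, and these images have measure zero. $\square$

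**Example 1.** Suppose that $\omega$ is closed, and write its pullback as $\sigma\eta$. Then $d\eta=-(d\sigma/\sigma)\wedge\eta$, so a good $\eta$ has type I. Now let $f_1,\dots,f_q$ be nonconstant germs, and apply Theorem 1.2 to their product and their differentials. On a single model, every $f_l$ becomes a monomial, and every $df_l$ becomes a monomial times a nowhere vanishing logarithmic form.

**Example 2.** Over $\mathbf C$, consider Euler's form $\omega=x^2dz-(z-x)\,dx$. With $y=z-x$ we have
$$\frac{\omega}{x}=-y\,\frac{dx}{x}+x\Big(dy+x\,\frac{dx}{x}\Big),$$
which has type II. The divergent series $z=\sum_{j\ge1}(j-1)!\,x^j$ defines a formal invariant curve, and its strict transform under any sequence of blowups is still divergent. At a point of type I on a surface, every formal invariant curve converges, by the theorems of Cauchy and of Briot and Bouquet. So no sequence of blowups gives type I everywhere.
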